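# A short proof that planar point sets determine linearly many pairwise crossing segments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every geometric graph with $n$ vertices and $\delta n^2$ edges has at least $2^{-14}\delta^6n$ pairwise crossing edges. This implies and strengthens both parts of the main theorem of Pach, Rubin and Tardos. The proof uses a rotating line and double counting, and relies on no outside results.

## 1. Background and result

All point sets are finite and in general position, meaning that no three points are collinear. A *geometric graph* has such a set as its vertices and straight segments as its edges. Logarithms are to base 2.

Aronov, Erdős, Goddard, Kleitman, Klugerman, Pach and Schulman [1] proved that any $n$ points determine $\Omega(\sqrt n)$ pairwise crossing segments. The conjectured order is $n$. Pach, Rubin and Tardos [4] proved the following.

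**Theorem A.**

(i) Any $n\ge2$ points determine at least $n/2^{O(\sqrt{\log n})}$ pairwise crossing segments.

(ii) There is an absolute constant $c$ such that every geometric graph with $n$ vertices and at least $n^{2-\varepsilon}$ edges, where $\varepsilon>(\log n)^{-2/3}$, has at least $n^{1-c\sqrt\varepsilon}$ pairwise crossing edges.

These are the best bounds I know of, and theirs is the simplest proof I know of, although I could not search the recent literature. We prove a stronger statement by a much shorter argument.

**Theorem 1.** *Every geometric graph with $n$ vertices and $\delta n^2>0$ edges has at least $2^{-14}\delta^6 n$ pairwise crossing edges.*

In particular, the conjectured linear bound holds.

**Theorem 1 implies Theorem A.** For (i), the complete graph has $\delta\ge1/4$, so it has at least $2^{-26}n$ pairwise crossing edges.

For (ii), take $c=20$. If $\varepsilon\ge1$, a single edge suffices. Otherwise $(\log n)^{-2/3}<\varepsilon<1$, which gives $\varepsilon\log n>1$, that is, $n^\varepsilon>2$. Since $\delta\ge n^{-\varepsilon}$, we get
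$$2^{-14}\delta^6n\ \ge\ n^{1-20\varepsilon}\ \ge\ n^{1-20\sqrt\varepsilon}.\qquad\square$$

**What is new and what is borrowed.** The new ingredient is Lemma 2, which extracts a crossing family from two separated sets in one step. It replaces the poset decomposition, the use of Mirsky's theorem and the multiscale recursion in [4]. That recursion is the source of the factor $2^{O(\sqrt{\log n})}$. We also need no cuttings, $\varepsilon$-nets or duality.

The quantity $\iota$ below, and the idea of summing it over pairs of clusters, come from [4]. The rotating line is a classical tool in the study of $k$-sets [2, 3]. A link between halving lines and pairwise crossing segments appears in work of Pach and Solymosi [5]. Lemma 3 is Willard's partition [6], which we prove for completeness.

## 2. The rotating line

Two nonempty point sets $A,B$ are *separated* if they lie strictly on opposite sides of some line. Given such sets, choose coordinates so that $A$ lies in $x<0$ and $B$ lies in $x>0$. Fix an integer $k$ with $1\le k<|A|+|B|$.

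At *time* $s\in\mathbb R$, give the point $(x,y)$ the *height* $y-sx$. Thus $q$ is lower than $p$ exactly when $q$ lies below the line of slope $s$ through $p$. By general position, no three points of $A\cup B$ ever have the same height.

Let $L$ be the set of the $k$ lowest points of $A\cup B$, and let $s$ increase from $-\infty$ to $\infty$. The set $L$ changes exactly when the $k$-th and $(k+1)$-st lowest points are tied. This happens when $s$ is the slope of a line $pq$, with $p,q\in A\cup B$, that has exactly $k-1$ points of $A\cup B$ strictly below it. Call such a pair $pq$ a *$k$-swap*, or simply a *swap*. Distinct $k$-swaps occur at distinct times.

A swap is *mixed* if it has one point in each of $A$ and $B$, and *pure* otherwise. We use two facts.

**(F1)** At a swap $pq$, one of $p,q$ leaves $L$ and the other enters. At that moment, any other point belongs to $L$ if and only if it lies below the line $pq$.

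**(F2)** At a mixed swap, the point of $A$ leaves and the point of $B$ enters, because heights increase in $A$ and decrease in $B$. So $|L\cap A|$ falls by one and $|L\cap B|$ rises by one. At a pure swap, neither number changes.

## 3. Crossing edges between two separated sets

A line *splits* a set if the set has points strictly on both sides of it. Let $\iota(A,B)$ be the number of unordered pairs in $A$ whose line splits $B$, plus the number of unordered pairs in $B$ whose line splits $A$.

**Lemma 2.** *Let $A,B$ be separated sets of vertices in a geometric graph in which every family of pairwise crossing edges has size at most $t$. Then the number $e(A,B)$ of edges between $A$ and $B$ satisfies*
$$e(A,B)\le(|A|+|B|)\,t+2\,\iota(A,B).$$

**Proof.** Fix a value of $k$ for which a mixed $k$-swap exists. Consider only the closed time interval from the first mixed swap to the last, which we call the *window*. Let $u_k$ be the number of pure swaps in the window.

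*Step 1: every pure swap in the window is counted by $\iota(A,B)$.*

Such a swap has a mixed swap before it and another after it. By (F2), at that moment
$$0<|L\cap A|<|A|\qquad\text{and}\qquad 0<|L\cap B|<|B|.$$
By (F1), its line therefore splits $B$ if the pair lies in $A$, and splits $A$ if the pair lies in $B$.

*Step 2: after discarding at most $2u_k$ mixed swaps, each endpoint of a remaining mixed swap takes part in no other swap in the window.*

Say that a point *retreats* when it belongs to $A$ and enters $L$, or belongs to $B$ and leaves $L$. A mixed swap involves no retreat, and a pure swap involves exactly one. So there are $u_k$ retreats in the window.

Discard every mixed swap that has an endpoint retreating at some time in the window. Each point alternately enters and leaves $L$. Hence a point with $d\ge1$ retreats in the window takes part in at most $d+1\le2d$ mixed swaps, and we have discarded at most $2u_k$ swaps. By the same alternation, a point with no retreat in the window takes part in at most one swap there.

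*Step 3: the remaining mixed swaps, viewed as segments, cross pairwise.*

Let $ab$ and $a'b'$ be two of them. By Step 2, their four endpoints are distinct. Within the window, $a'$ and $b'$ enter or leave $L$ only when they swap with each other, so at every other moment exactly one of them is in $L$. Applying (F1) at the swap $ab$ shows that $a'$ and $b'$ lie on opposite sides of the line $ab$. Symmetrically, $a$ and $b$ lie on opposite sides of the line $a'b'$. Hence the two segments cross.

By Steps 2 and 3, at most $t+2u_k$ of the mixed $k$-swaps are edges of the graph. Now sum over $k$. Every edge between $A$ and $B$ is a mixed $k$-swap for some $k$. No pair is a $k$-swap for two values of $k$, so Step 1 gives $\sum_k u_k\le\iota(A,B)$. The lemma follows. $\square$

## 4. Partitioning into clusters

**Lemma 3.** *Let $j\ge0$ and $m\ge1$ be integers. Any set of $4^jm$ points can be partitioned into $4^j$ pairwise separated sets of size $m$, called clusters, so that every line meets the convex hulls of at most $3^j$ clusters.*

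**Proof.** We use induction on $j$. The case $j=0$ is trivial.

For $j\ge1$, halve the set by a line into separated sets $A$ and $B$. Run the process of Section 2 with $k=|A|=|B|$, which is even. Initially $L=A$, and finally $L=B$. By (F2), at some time between swaps $L$ consists of half of $A$ and half of $B$. A line of the corresponding slope separates $L$ from the other points.

The two lines form four open convex quadrants, each containing a quarter of the points. Partition each quarter by induction. Clusters in different quadrants are separated by one of the two lines.

Any line meets at most three of the open quadrants, since it crosses each of the two lines at most once. It therefore meets at most $3\cdot3^{j-1}$ cluster hulls. $\square$

## 5. Proof of Theorem 1

Let $t\ge1$ be the largest number of pairwise crossing edges. Let $j$ be the least integer with $(3/4)^j\le\delta/4$, and put $r=4^j$. Then $j\ge1$ and $(4/3)^{j-1}<4/\delta$. Since $4<(4/3)^5$,
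$$r=4\cdot4^{j-1}\le4\,(4/\delta)^5=2^{12}\delta^{-5}.$$
It therefore suffices to prove that $t\ge\delta n/(4r)$. This is trivial if $r>n$, so assume $r\le n$.

Put $m=\lceil n/r\rceil$, so that $rm\le2n$ and $m-1\le n/r$. Add isolated vertices, keeping general position, until there are $rm$ vertices. Partition them into $r$ clusters by Lemma 3. The number of pairs of vertices lying in a common cluster is
$$W=\frac{rm(m-1)}2\le\frac{n^2}{r}.$$
The line through such a pair meets the hull of its own cluster, so it splits at most $3^j-1$ other clusters. Summing over unordered pairs of distinct clusters gives
$$\sum_{\{A,B\}}\iota(A,B)\le(3^j-1)\,W.$$

At most $W$ edges lie inside clusters, and Lemma 2 bounds the number of edges between any two clusters. Hence
$$
\begin{aligned}
\delta n^2&\le W+\binom r2\,2mt+2(3^j-1)W\\
&\le 2rnt+2(3/4)^jn^2\\
&\le 2rnt+\tfrac12\delta n^2 .
\end{aligned}
$$
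Thus $t\ge\delta n/(4r)\ge2^{-14}\delta^6n$. $\blacksquare$

**Remark (a better constant for complete graphs).** Any $n\ge2$ points determine more than $n/768$ pairwise crossing segments. This is trivial for $n<64$. Otherwise, keep $64m$ of the points, where $m=\lfloor n/64\rfloor$, and apply Lemma 3 with $j=3$. Summing Lemma 2 over the $2016$ pairs of clusters gives
$$2016\,m^2\le4032\,mt+2\cdot26\cdot32\,m^2.$$
So $t\ge11m/126>m/12$, and by integrality $12t\ge m+1>n/64$.

## References

These are cited for credit only. No proof above depends on them.

1. B. Aronov, P. Erdős, W. Goddard, D. J. Kleitman, M. Klugerman, J. Pach and L. J. Schulman, *Crossing families*, Combinatorica 14 (1994).
2. P. Erdős, L. Lovász, A. Simmons and E. G. Straus, *Dissection graphs of planar point sets*, in A Survey of Combinatorial Theory, North-Holland, 1973.
3. L. Lovász, *On the number of halving lines*, Ann. Univ. Sci. Budapest. Eötvös Sect. Math. 14 (1971).
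4. J. Pach, N. Rubin and G. Tardos, *Planar point sets determine many pairwise crossing segments*, Proc. STOC 2019, 1158–1166; arXiv:1904.08845.
5. J. Pach and J. Solymosi, *Halving lines and perfect cross-matchings*, in Advances in Discrete and Computational Geometry, Contemp. Math. 223, AMS, 1999.
6. D. E. Willard, *Polygon retrieval*, SIAM J. Comput. 11 (1982).
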